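\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmDW}{Theorem DW (Derenthal--Wei)}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
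\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Strong approximation for norm equations]{Strong approximation for norm equations with a quadratic polynomial over any ground number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/F$ be an extension of number fields and let $P\in F[t]$. Derenthal and Wei asked whether, subject to an unboundedness condition, the Brauer--Manin obstruction controls strong approximation off an archimedean place on the variety $N_{K/F}(\mathbf x)=P(t)$. They proved this when $P$ is an irreducible quadratic and $K$ is a quartic extension containing its roots. We answer their question affirmatively for every ground field $F$, every extension $K$ and every separable quadratic $P$, irreducible or not. The proof supplies an unconditional substitute for Schinzel's hypothesis, namely values of $P$ which, up to a fixed factor, are composed of primes that split completely in a prescribed field.
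\end{abstract}
\maketitle

\section{Introduction}

Let $K/F$ be an extension of number fields and let $P\in F[t]$ be separable and non-constant. Once a basis of $K$ over $F$ is chosen, the equation
\begin{equation}\label{main}
N_{K/F}(\mathbf x)=P(t)
\end{equation}
defines a smooth affine variety $\cX$ over $F$. By the reciprocity law, its rational points lie in the Brauer--Manin set $\cX(\mathbb A_F)^{\Br}$. One would like to know whether anything else constrains them.

For quadratic $P$, the Hasse principle and weak approximation are well understood when $F=\Q$. Heath-Brown and Skorobogatov \cite{HBS} treated reducible $P$. Derenthal, Smeets and Wei \cite{DSW} treated irreducible $P$, building on work of Browning and Heath-Brown \cite{BHB}. These arguments let the denominator of $t$ vary, and so they say nothing about integral points.

Integral points are governed by strong approximation. Here one fixes an archimedean place $v_0$ of $F$ and asks for the closure of $\cX(F)$ in the adelic space $\cX(\mathbb A_F^{v_0})$, from which $v_0$ is omitted. If $P$ and $K/F$ are both quadratic, then $\cX$ is an affine quadric and the work of Colliot-Th\'el\`ene and Xu \cite{CTX} applies. In general, the fibration of $\cX$ over the $t$-line has non-split fibres, and its smooth fibres have infinite Brauer groups modulo constants. Colliot-Th\'el\`ene and Harari \cite{CTH} singled out these two features as obstacles to the fibration method. Some cases are known under Schinzel's hypothesis \cite{CWX,Mit}. The unconditional result closest to ours is \cite[Theorem 1.1]{DW}.

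\begin{thmDW}
Let $P(t)=c(t^2-a)$ be irreducible, and suppose that $[K:F]=4$ and $\sqrt a\in K$. If $t$ is unbounded on $\cX(F_{v_0})$, then $\cX(F)$ is dense in the image of $\cX(\mathbb A_F)^{\Br}$ in $\cX(\mathbb A_F^{v_0})$.
\end{thmDW}

The hypothesis on $K$ makes the universal torsors of $\cX$ into families of quadrics. Derenthal and Wei also showed that some unboundedness condition is necessary, and they formulated the general problem as \cite[Question 1.3]{DW}. We solve it for separable quadratic polynomials in one variable.

\begin{theorem}\label{T1}
Let $K/F$ be any extension of number fields, let $P\in F[t]$ be a separable quadratic polynomial, and let $v_0$ be an archimedean place of $F$. Let $\Sigma$ be the union of the unbounded connected components of the image of $\cX(F_{v_0})$ in the $t$-line. Then every point of $\cX(\mathbb A_F)^{\Br}$ with $t_{v_0}\in\Sigma$ can be approximated arbitrarily well in $\cX(\mathbb A_F^{v_0})$ by points of $\cX(F)$.
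\end{theorem}

The condition $t_{v_0}\in\Sigma$ is automatic if $v_0$ is complex, if $K$ has a real place above $v_0$, or if the leading coefficient of $P$ is positive at $v_0$. This gives the following.

\begin{corollary}
In the setting of Theorem \ref{T1}, the Brauer--Manin obstruction is the only obstruction to the integral Hasse principle for \eqref{main}, except possibly when $F$ is totally real, $K$ is totally imaginary and the leading coefficient of $P$ is totally negative.
\end{corollary}

In the excluded case, only finitely many integers $t$ can occur in \eqref{main}.

Schinzel's hypothesis is not known for a single irreducible quadratic polynomial over $\Q$. Our second result shows what takes its place in the proof.

\begin{theorem}\label{T2}
Let $F$, $P$ and $v_0$ be as above, let $L/F$ be a finite extension, and let $\mathfrak m$ be a non-zero integral ideal of $F$. Let $t_0\in F$ satisfy $P(t_0)\neq0$. If $v_0$ is real, assume that $P(t_0)$ and the leading coefficient of $P$ have the same sign at $v_0$. Then there are infinitely many $t\in t_0+\mathfrak m$, arbitrarily close to $t_0$ at the other archimedean places, such that $P(t)/P(t_0)$ is an algebraic integer all of whose prime factors in $F$ split completely in $L$.
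\end{theorem}

Our method descends from the study of divisibility graphs by Tao \cite{Tao}, Helfgott and Radziwi\l\l{} \cite{HR}, and Pilatte \cite{Pil}. Its closest relative is OpenAI's work on shifted primes \cite{OA1,OA2}; see also Walsh \cite{Wal}. In particular, \cite{OA2} uses primitive vectors labelled by small primes, auxiliary multipliers that confine a walk, a model with random projective lines, and a high signed moment. All of these appear below. We do not use the operator theorems of those papers. Instead we prove a short one, Proposition \ref{trace}, which is insensitive to the ground field. Its cancellation is made exact by a Poisson process, and a separate family of primes provides the confinement. We also use the method of Matom\"aki and Radziwi\l\l{} \cite{MR}, which J\"arviniemi and Ter\"av\"ainen \cite{JT} adapted to narrow sectors.

We do not obtain the expected number of integral points, and the argument does not extend to $\deg P\geq3$.

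\subsection*{Notation}
We write $\oo$ for the ring of integers of $F$, and put $d=[F:\Q]$, $d_0=[F_{v_0}:\R]$ and $F_\infty=F\otimes_\Q\R$. We use the subscript $\infty$ in the same way for other algebras. The absolute norm on ideals of $F$ and on $F_\infty$ is $\|\cdot\|$. Boxes and cubes refer to fixed real coordinates, and volume is normalized so that $\oo$ has covolume $1$. The letter $w$ denotes an archimedean place of $F$ other than $v_0$, and $c_0$ denotes a positive constant that may change from line to line.

\section{Heuristics, reduction to a determinant equation, and plan of the proof}

\subsection{The heuristics}
Let $k=F[t]/(P)$, which is either a quadratic field extension or $F\times F$, and let $\theta$ be the class of $t$. Descent reduces our problem to writing $t-\theta$, up to a fixed factor, as a product of primes that split completely in a large field. If we group these primes as $\bar uv$, the problem becomes a determinant equation $[u,v]=1$.

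Multiplying both $u$ and $v$ by a further split prime $\pi$ gives a solution of $[u,v]=N\pi$. Thus we are looking for those solutions of the second equation in which $\pi$ divides both variables. Without this divisibility condition the average over $\pi$ can be evaluated. One expects the condition to affect the count only through its probability, and the main task is to prove a version of this.

\subsection{The reduction}
Let $z\mapsto\bar z$ be the non-trivial automorphism of $k/F$, put $Nz=z\bar z$, and let $\OO$ be the maximal order of $k$. Given $\omega\in k^\times\setminus F$, set
\[
\Lambda=\oo+\oo\omega,\qquad [a+b\omega,a'+b'\omega]=ab'-a'b.
\]
Then $[zu,zv]=Nz\,[u,v]$ and $[u,v]=[1,\bar uv]$. We call $a+b\omega\in\Lambda$ \emph{primitive} if $(a,b)=\oo$.

Let $L/F$ be a Galois extension that splits $P$, and identify $L\otimes_Fk$ with $L\times L$ in the usual way. The norm of $(\Xi,\Xi')$ down to $k$ is $\cN\Xi\cdot\overline{\cN\Xi'}$. Here $\cN\Xi=N_{L/k}\Xi$ if $k$ is a field, and $\cN\Xi=(N_{L/F}\Xi,1)$ otherwise.

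An even positive integer $M$ is \emph{admissible} if the following two conditions hold.
\begin{enumerate}[(i)]
\item Every prime ramified in $L/F$ divides $M$, and $\Lambda[1/M]=\OO[1/M]$.
\item There is an ideal $\fM$ of $\OO$, supported on the primes dividing $M$, such that $\fM\Lambda\subset\Lambda$ and, locally at these primes, the norms of the pairs with $\Xi\equiv\Xi'\equiv1\pmod M$ form the group $1+\fM$.
\end{enumerate}
If $M$ satisfies (i), then all its large powers are admissible. Indeed, near $1$ the $p$-adic logarithm turns the norm into the trace.

\begin{proposition}\label{key}
Let $M$ be admissible, and let $\gamma\in\Lambda$ be primitive with $\gamma/\omega\in1+\fM$ locally at the primes dividing $M$. Let $\by,\by'\in L_\infty^\times$, and suppose that
\[
\bb=\gamma\,\cN\by\,\overline{\cN\by'}
\]
equals $1$ at $v_0$ and lies in $F_w^\times+\omega$ at every $w$. Then there are infinitely many $t\in\oo$ such that
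\[
t+\omega=\gamma\,\cN\Xi\,\overline{\cN\Xi'},
\]
where $\Xi$ and $\Xi'$ are products of prime elements of $L$ that have degree one over $\Q$ and are congruent to $1$ modulo $M$. Moreover, $\Xi$ and $\Xi'$ can be taken arbitrarily close to $\by$ and $\by'$ above every $w$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{T2}]
Enlarge $L$ so that it is Galois and splits $P$. Take $\gamma=\omega=\pm(t_0-\theta)$, with the sign that makes $\gamma$ positive at the real places of $k$ above $v_0$. The norm maps the identity component of $(L_\infty^\times)^2$ openly onto that of $k_\infty^\times$. Hence suitable $\by,\by'$ exist, and they can be taken close to $1$ above every $w$. Proposition \ref{key} gives $t'\in\omega\fM\cap F$, which lies in $\mathfrak m$ if $M$ is sufficiently divisible. For $t=t_0\pm t'$ we have $P(t)/P(t_0)=N_{L/F}(\Xi\Xi')$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{T1}]
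Since $t_{v_0}\in\Sigma$, the component at $v_0$ can be moved along a path until $|t_{v_0}|$ is large. This does not change the Brauer--Manin pairing.

The variety $\cX$ has only constant invertible functions and a finitely generated geometric Picard group. So the adelic point lifts to a universal torsor \cite[Theorem 3]{Sko}. Put $E=K\otimes_Fk$. By \cite[Proposition 2 and Remark 2]{DSW}, over the open set $P(t)\ne0$ this torsor and its map to $\cX$ are given by
\begin{equation}\label{torsor}
t-\theta=\varrho N_{E/k}(\xi),\qquad \mathbf x=x_0N_{E/K}(\xi),
\end{equation}
for some $\varrho\in k^\times$ and $x_0\in K^\times$.

Let $L\supset K$ be Galois over $F$ and split $P$. Choose an even integer $M_0$ whose set $S$ of prime divisors in $F$ contains the finite places where approximation is prescribed and the primes ramified in $L$. We also require that, outside $S$, the elements $\varrho,x_0$ are units, $\oo[\theta]=\OO$, and the chosen basis of $K$ is an integral basis. After a small perturbation, we have solutions $(t_v,\xi_v)$ of \eqref{torsor} at $S$ and at infinity. Since the norm is open, we may assume that there is $t_0\in\oo[1/M_0]$ with $t_v=t_0$ for all $v\in S$ and $t_w\neq t_0$ for all $w$.

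Let $\pm$ be the sign of $t_{v_0}$ if $v_0$ is real, and $+$ otherwise. Put $\omega=\pm(t_0-\theta)$, and let $M$ be a large power of $M_0$. By Hecke's equidistribution theorem, there is $\xi_0\in E^\times$ with the following properties. It is very close to $\xi_v$ at $S$ and at every $w$. It has the signs of $\xi_{v_0}$ above $v_0$. Its divisor outside $S$ consists of one prime of degree one in each factor of $E$, and these lie over distinct rational primes.

Then $\gamma=\pm\varrho N_{E/k}(\xi_0)$ satisfies the hypotheses of Proposition \ref{key}, with $\by,\by'$ close to $1$ above every $w$ and $\bb_w=\pm(t_w-\theta)$. If $t',\Xi,\Xi'$ are given by that proposition, then
\[
t=t_0\pm t',\qquad \xi=\xi_0N_{L\otimes k/E}(\Xi,\Xi')
\]
solve \eqref{torsor}. This solution is integral outside $S$, and it is close to $(t_v,\xi_v)$ at $S$ and at every $w$.
\end{proof}

\subsection{Plan of the proof of Proposition \ref{key}}
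We solve $[u,cv]=1$, where $c$ is a product of many very small primes. The variables $u$ and $v$ each have three main prime factors, together with several primes that we call labels. Section \ref{part1} evaluates the count when the right-hand side $1$ is replaced by a random product of norms of labels. Section \ref{part2} expresses a signed combination of the two kinds of count as a matrix coefficient. The estimate of Section \ref{random} shows that this coefficient is negligible, so the counts with right-hand side $1$ cannot all vanish.

\section{Preparatory lemmas}

Fix the data of Proposition \ref{key} and a small $\eta>0$, which sets the accuracy of the approximation. Implied constants may depend on all of these. Let $J$ be a large integer, and put
\[
Q=\exp(J^4),\qquad T=\exp(J^6),\qquad Y_0=\exp(J^{13}/2).
\]
Let $\langle Y\rangle\in L_\infty^\times$ be the element of absolute norm $Y$ that equals $1$ above every $w$ and a single positive real number above $v_0$. Put $\bn(Y)=N_{L/F}\langle Y\rangle$, so that $\|\bn(Y)\|=Y$.

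\subsection{Lattice points and frames}
Let $\mathbf x\in F_\infty^\times$, let $\mathfrak c$ be a non-zero ideal, and let $\cI$ be a box of bounded diameter. After rescaling by a unit, the Lipschitz principle gives
\begin{equation}\label{lattice}
\#\{n\equiv r\ (\mathrm{mod}\ \mathfrak c):n/\mathbf x\in\cI\}=\vol(\cI)\mu+O(1+\mu^{1-1/d}),\qquad \mu=\|\mathbf x\|/\|\mathfrak c\|.
\end{equation}

A \emph{frame} is a pair $u=a+b\omega$, $u^*=a'+b'\omega$ in $\Lambda$ with $[u,u^*]=1$. We regard it as an element of $\SL_2(\oo)$ and put $\tau=a'/a$. Thus $u^*=\tau u+\omega/a$.

\begin{lemma}\label{frames}
Let $\cI_1$ and $\cI_2$ be boxes in fixed compact subsets of $F_\infty^\times$ and $F_\infty$, respectively, and let $\cI_3$ be a box of bounded diameter. Put $\mathcal W=\{a+b\omega:a\in\bn(Y)\cI_1,\ b/a\in\cI_2\}$. The number of frames with $u\in\mathcal W$ and $\tau\in\cI_3$ that reduce to a given element of $\SL_2(\oo/\fq)$ is
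\[
\frac{\vol(\mathcal W)\vol(\cI_3)}{\zeta_F(2)\,|\SL_2(\oo/\fq)|}+O\big(\|\fq\|^{O(1)}Y^{2-c_0}\big).
\]
\end{lemma}

\begin{proof}
Fix $a$ in its prescribed class, and let $b_0'$ represent the class of $b'$. The pair $(a',b)$ is prescribed modulo $\fq$ and must satisfy $a'b+1\equiv ab_0'\pmod{a\fq}$. Counting prime by prime, we find
\[
\|a\|\prod_{\fp\mid a,\ \fp\nmid\fq}(1-\|\fp\|^{-1})
\]
such pairs modulo $a\fq$.

Write $(a)=\mathfrak a_1\mathfrak a_2$, where $\mathfrak a_2$ is the largest divisor coprime to $\fq$. By Rankin's trick, the $a$ for which $\|\mathfrak a_1\|$ exceeds a small power of $Y$ contribute an acceptable error. For the other $a$, the Chinese remainder theorem expresses each Weyl sum of the points $(a'/a,b/a)\in(F_\infty/\fq)^2$ as $\|\mathfrak a_1\|$ Kloosterman sums modulo $\mathfrak a_2$. Weil's bound and the Erd\H os--Tur\'an--Koksma inequality give discrepancy $O(\|\fq\|^{O(1)}Y^{-c_0})$.

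Finally, we sum over $a$ using \eqref{lattice} and M\"obius inversion. The mean value of the product above is $\prod_{\fp\nmid\fq}(1-\|\fp\|^{-2})$, which gives the stated main term.
\end{proof}

\subsection{Prime elements}
We use two estimates of Coleman \cite{Col}. Let $\psi$ be a unitary Hecke character of $L$, trivial on the diagonal positive reals, whose conductor has norm $q$. Let $V\geq100$ bound $|\Im s|$ and the archimedean parameters of $\psi$, and write $\sigma=\Re s$. Apart from a possible real zero of a real character,
\begin{equation}\label{zerofree}
L(s,\psi)\ne0\quad\text{for}\quad \sigma\geq1-\frac{c_0}{\log q+(\log V)^{2/3}(\log\log V)^{1/3}}.
\end{equation}
If $q=1$, $1/2\leq\sigma\leq1$ and $s$ stays away from the pole, then
\begin{equation}\label{growth}
L(s,\psi)\ll V^{O((1-\sigma)^{3/2})}\log V.
\end{equation}

Let $\cB(r)\subset L_\infty$ be the cube of radius $r$ about $0$. For a box $\cU$ and $\mathbf z\in\{1,\by,\by'\}$, let $\cP(Y,\cU,\mathbf z)$ be the set of prime elements $\Pi\equiv1\pmod M$ of degree one that have the form
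\[
\Pi=\langle Y\rangle\mathbf z\exp\xi,\qquad \xi\in\cU.
\]
We omit $\mathbf z$ when it is $1$. The \emph{continuous model} of $\xi$ is the random point $\xi^*\in\cU$ whose density is proportional to $x/\log x$, where $x$ is the absolute norm of $\langle Y\rangle\mathbf z\exp\xi^*$.

\begin{lemma}\label{PNT}
There is an infinite set of integers $J$ along which the following holds for every fixed $A$. Let $Y\geq Y_0$, and let $\cU\subset\cB(10\eta)$ be a box of volume at least $1/T$. Then $|\cP(Y,\cU,\mathbf z)|\asymp\vol(\cU)Y/\log Y$.

Let $\Pi$ be uniform in this set. Let $\chi$ be a character of the invertible residue classes of $L$ to a modulus that is divisible by $M$ and has norm at most $T$. Let $\ell$ be a real linear form on $L_\infty$. Assume that $|\ell|\leq T^A$, or that $\log Y\geq J^{100}$ and $|\ell|\leq Y^A$. Then
\[
\E\,\chi(\Pi)e^{i\ell(\xi)}=\delta_\chi\,\E\,e^{i\ell(\xi^*)}+O_A(T^{-A}),
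\]
where $\delta_\chi=1$ if $\chi$ is trivial on the classes congruent to $1$ modulo $M$, and $\delta_\chi=0$ otherwise.
\end{lemma}

\begin{proof}
By the Landau--Page theorem, there is $c_1>0$ such that the primitive real characters of $L$ with conductor of norm at most $T$ have between them at most one zero in $(1-2c_1/J^6,1)$. We keep those $J$ for which they have none in $(1-c_1/J^6,1)$. If a large $J$ is rejected because of a zero $\beta$, then the least $J'>J$ with $1-\beta\geq c_1/J'^6$ is kept. So infinitely many $J$ are kept.

Our region embeds in the id\`ele class group modulo the relevant congruence subgroup. Smooth its boundary at scale $T^{-A'}$, with $A'$ large, and apply Fourier inversion on that group. Up to a negligible tail, this gives Hecke characters with parameters at most $O(|\ell|)+T^{O(1)}$ and coefficients of total mass $T^{O(1)}$. By \eqref{zerofree}, each resulting prime sum equals its polar term plus $O(Y\exp(-c_0J^7))$. The polar terms give the continuous model. The same argument, applied to a majorant of the boundary region, bounds the smoothing error.
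\end{proof}

\subsection{Mean value estimates}
For $\lambda\in k_\infty$, let $\vartheta(\lambda)\in\R^{d_0}$ be the trace-zero part of its component at $v_0$, in fixed coordinates.

\begin{lemma}\label{mean}
\begin{enumerate}[(a)]
\item Let $r\geq1$. Let $\mathbf x\in k_\infty^\times$ lie in a fixed compact set away from $v_0$, and put $Y=\|N\mathbf x\|$. Let $z=\mathbf x\exp\lambda_z$ run over elements of $\Lambda$ that are pairwise non-proportional over $F$ and have $|\lambda_z|\leq r$. If $\mathcal M\subset\Z^{d_0}$ is a cube with $O(Y)$ points, then
\[
\sum_{m\in\mathcal M}\Big|\sum_za_ze^{im\cdot\vartheta(\lambda_z)}\Big|^2\leq e^{O(r)}Y\sum_z|a_z|^2.
\]
\item Let $\Pi$ be uniform in $\cP(Y,\cU)$, where $\cU$ is a fixed small box, and let $|a(\Pi)|\leq1$. Let $\ell$ run over $Y^{o(1)}$ linear forms of size at most $Y^3$ with mutual distances $\gg1$. Then
\[
\sum_\ell|\E\,a(\Pi)e^{i\ell(\xi)}|^2\ll\log Y.
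\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that distinct $z,z'$ satisfy
\[
1\leq\|[z,z']\|\leq e^{O(r)}Y|\vartheta(\lambda_z)-\vartheta(\lambda_{z'})|^{d_0}.
\]
Split the range of $\vartheta$ into $O(r^2)$ unit cubes and apply the large sieve in each.

For (b), let $\phi$ be a fixed smooth majorant of $\cU$ with small support. Summing over all integers $\langle Y\rangle\exp\xi$ of $L$, we have
\[
\sum\phi(\xi)e^{i\ell(\xi)}\ll_A Y(1+|\ell|)^{-A}+Y^{1-c_0}\qquad(|\ell|\leq2Y^3).
\]
This follows by expanding in unramified Hecke characters and using \eqref{growth} on a fixed line close to $\sigma=1$. The Hal\'asz--Montgomery inequality now gives the claim.
\end{proof}

We shall also use Huxley's large sieve \cite{Hux} in the following form. If $a_n$ is supported on $n\in\oo$ with $n/\bn(Y^2)$ bounded, then
\begin{equation}\label{huxley}
\sum_{\|\fq\|\ll Y}\ \sum_{\chi}\Big|\sum_na_n\chi(n)\Big|^2\ll Y^2\sum_n|a_n|^2,
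\end{equation}
where $\chi$ runs over the primitive characters of $(\oo/\fq)^\times$.

\section{A moment estimate for a random signed matrix}\label{random}

This section involves no arithmetic. Let $\Omega$ be a finite set of \emph{positions}, and let $\cP_1,\dots,\cP_J$ be disjoint non-empty finite sets of \emph{labels}. Each label $\pi$ comes with an integer $p_\pi$ and a partition of $\Omega$ into $p_\pi+1$ possibly empty sets, called $\pi$-\emph{lines}.

A \emph{type} is a vector $\mathbf e=(e_j)$ with $e_j\in\cP_j\cup\{*\}$. For each type we are given symmetric weights $W(x,x';\mathbf e)\geq0$ on $\Omega\times\Omega$. We assume the following.
\begin{enumerate}[(W1)]
\item If $W(x,x';\mathbf e)>0$ and $e_j\ne*$, then $x$ and $x'$ lie on the same $e_j$-line.
\item For all $x$ and $\mathbf e$, we have $\sum_{x'}W(x,x';\mathbf e)\leq1$.
\item If $\pi$ is not an entry of $\mathbf e$, then the part of this sum coming from any one $\pi$-line is at most $\delta$.
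\end{enumerate}

Put $\epsilon=1/20$ and $\rho=e^{-J}$, and let
\[
V_j=\sum_{\pi\in\cP_j}\frac{\rho}{p_\pi+1},\qquad \mu(\pi)=\frac{\rho}{(p_\pi+1)V_j}\quad(\pi\in\cP_j).
\]
For $\pi,\pi'\in\cP_j$, define
\begin{equation}\label{bj}
b_j(\pi,\pi';e)=
\begin{cases}
(1-\epsilon)/V_j&\text{if }e=*,\\
\epsilon\,\mathbf 1_{e=\pi}&\text{if }e\ne*\text{ and }\pi=\pi',\\
-\epsilon\mu(e)/V_j&\text{if }e\neq*\text{ and }\pi\neq\pi'.
\end{cases}
\end{equation}
We call these three cases a \emph{refresh}, a \emph{keep} and a \emph{swap}.

Now retain each label independently with probability $\rho e^{-\rho}$, and independently choose one of its lines uniformly at random. A \emph{state} is a tuple $(x;\pi_1,\dots,\pi_J)$ in which every $\pi_j\in\cP_j$ is retained and its chosen line contains $x$. Let $B$ be the symmetric matrix on states with entries
\begin{equation}\label{B}
\sum_{\mathbf e}W(x,x';\mathbf e)\prod_{j=1}^Jb_j(\pi_j,\pi_j';e_j).
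\end{equation}

\begin{proposition}\label{trace}
Let $R\geq4$ be even. Suppose that $V\leq V_j\leq1$ for all $j$, that $\mu(\pi)\leq\delta$ for all $\pi$, and that $2JR^2\delta(200R/V)^J\leq1$. Then
\[
\E\tr B^R\leq3|\Omega|\,106^J\,0.98^{JR}.
\]
\end{proposition}

The proof occupies the next three subsections.

\subsection{Passing to a Poisson process}
At each pair consisting of a label $\pi$ and a $\pi$-line, place independently a Poisson number of distinguishable \emph{points}, with mean $\rho/(p_\pi+1)$. Define states and the matrix \eqref{B} with points in place of retained labels. In \eqref{bj}, the condition $\pi=\pi'$ now means that the two points coincide.

The labels that receive exactly one point, together with their lines, have the distribution described above. So the original matrix is a principal submatrix of the new one. By interlacing, it suffices to bound the moment of the new matrix.

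Expand the trace as a sum over closed walks $x_0,\dots,x_R=x_0$ with types $\mathbf e_1,\dots,\mathbf e_R$. For each slot $j$, partition the times $0,\dots,R-1$ into \emph{blocks} according to which point is used. By the factorial moments of the Poisson distribution, the expectation is obtained by summing over these partitions and integrating each block independently against the intensity. The total intensity of the points of slot $j$ whose line contains a given position is $V_j$.

\subsection{The cancellation}
Fix the positions, the types and a slot $j$. Call step $i$ \emph{active} if $e_{i,j}\neq*$. Call it \emph{isolated} if it is active, $2\leq i\leq R-2$, and steps $i-1$ and $i+1$ are inactive.

Suppose that step $i$ is isolated, with $e_{i,j}=e$, and that $\{i-1,i\}$ is a union of blocks. The neighbouring factors $b_j$ are constant, so the integral over these blocks separates from the rest. If $\{i-1,i\}$ is one block, the integral is $\epsilon\mu(e)V_j$, by (W1). If it consists of two blocks, the integral is $-(\epsilon\mu(e)/V_j)V_j^2$. These values cancel.

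Different isolated steps have disjoint pairs of times. Group the partitions according to the set of isolated steps for which the pair is a union of blocks. Only the group for which this set is empty survives.

Say that a time $i\geq1$ is a \emph{return} in slot $j$ if it joins an earlier block other than by a keep. Split each block into maximal runs joined by keeps. Every run of a block except the first starts with a return. In a surviving partition, each isolated step contains a run whose block has at least two runs. Hence
\begin{equation}\label{returns}
\#\{\text{isolated steps in slot }j\}\leq2\,\#\{\text{returns in slot }j\}.
\end{equation}

\subsection{Summing the surviving terms}
We now take absolute values. By \eqref{returns}, we may insert a factor $1/10$ for each isolated step in each slot, provided that we also insert $100^J$ for each time at which some slot returns. We then sum over all partitions.

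The start of the walk contributes $|\Omega|\prod_jV_j$. The closing step contributes at most $\prod_jV_j^{-1}$. Consider a step $i\leq R-1$, given the past and given which slots refresh, keep or swap. Attach the weights $1-\epsilon$, $\epsilon$ and $\epsilon$ to these three choices. The type is then determined in the keep slots and has law $\mu$ in the swap slots.

If no slot returns, the integrals over new blocks cancel the factors $1/V_j$, and (W2) bounds the remaining sum by $1$. If some slot returns, then $x_i$ lies on one of at most $JR$ known lines. Each such line receives weight at most $2\delta$: we use (W3) unless its label is drawn in a swap, and that has probability at most $\delta$. The choices of blocks cost at most $(1+R/V)^J$. So the steps with a return contribute at most
\[
2JR\delta\,(1+R/V)^J100^J\leq1/R.
\]

It follows that $\E\tr B^R\leq3|\Omega|S^J$, where $S$ is a sum over words of length $R-1$. An inactive letter has weight $0.95$, an active letter has weight $0.1$, and an isolated letter has a further factor $0.1$.

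Append an inactive letter, and cut the word into pieces, each consisting of $l\geq0$ active letters followed by an inactive one. Put $g_1=0.01$, and $g_l=0.1^l$ for $l\ne1$. A piece has weight $0.95g_l$, except that the first and last pieces may be ten times heavier. Since
\[
\sum_{l\geq0}0.95\,g_l\,0.98^{-l-1}<0.991,
\]
induction on the length gives $0.95S\leq100\cdot0.98^R$. This proves Proposition \ref{trace}. \qed

\section{Proof of Proposition \ref{key} -- Part I: The averaged equation}\label{part1}

\subsection{The variables}
Let $J$ tend to infinity in the set given by Lemma \ref{PNT}. We shall choose three large integer constants $A_1,A_2,A_3$, in this order. Put $Z=\exp(J^{A_3})$. Exponents in expressions $\exp(J^{O(1)})$ will not depend on $A_3$, so all such expressions are $Z^{o(1)}$.

Fix a box $\cU\subset\cB(1)$ that is disjoint from its images under the non-trivial elements of $\mathrm{Gal}(L/F)$. Units are discrete, so for $\eta'\leq\eta$ the elements of $\cP(Y,\eta'\cU)$ lie over distinct primes of $F$.

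\emph{Labels.} For $1\leq j\leq J$, put $Y_j=2^jY_0^2$ and $\cP_j=\cN\cP(Y_j,e^{-J}\cU)$. Then $|\cP_j|=Y_je^{-O(J)}$.

\emph{Main factors.} Let
\[
\alpha=\cN(\Pi_0\Pi_1)\,\overline{\cN\Pi_2},\qquad \beta=\gamma\,\cN(\Pi_0'\Pi_1')\,\overline{\cN\Pi_2'},
\]
where
\begin{gather*}
\Pi_0,\Pi_0'\in\cP(Y_0,\eta\cU),\qquad \Pi_1\in\cP(Z,\eta\cU),\qquad \Pi_2\in\cP(JZ,\eta\cU),\\
\Pi_1'\in\cP(Z,\cB(10\eta),\by),\qquad \Pi_2'\in\cP(JZ,\cB(10\eta),\by').
\end{gather*}
We count $\alpha$ and $\beta$ with their multiplicities, which are bounded. With $X_0=JY_0Z^2$, the numbers $N_\alpha,N_\beta$ of choices are $\gg X_0/(\log Z)^3$.

\emph{Small primes.} Put $Y_*=J^{A_1}$ and $C=Y_*^{J^3}$. We choose $2J^3$ groups, each consisting of $\lceil Y_*^{1-1/(6d)}\rceil$ primes from $\cP(Y_*,\cB(3\eta))$. We require that all these primes lie over distinct primes of $F$. We also require that, within each half of the list, every product of one prime from each group lies in $\langle C\rangle\exp\cB(2\eta)$.

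The groups can be chosen one at a time. Let $\xi$ be the sum of the centres used so far in the current half. By Hecke's theorem, $\cP(Y_*,-\xi+\cB(\eta))$ has $\gg Y_*/\log Y_*$ elements. If $A_1$ is large, some subcube of radius $\eta/J^3$ contains enough primes that lie over unused primes of $F$. We take the next group there, and the sum of the centres stays in $\cB(\eta)$.

Apply $\cN$ to the first half of the groups and its conjugate to the second half. We call the resulting sets $\mathcal R_i\subset k$ the groups of \emph{small primes}. Let $\cC$ be the set of products of one element from each $\mathcal R_i$. For $c\in\cC$, the quotient $c/\bn(C)$ is close to $1$ in $k_\infty^\times$. Note that $C=Q^{o(1)}$.

Given a partition $\{1,\dots,J\}=I_0\sqcup I_1\sqcup I_2$, choose $\alpha$, $\beta$ and $\pi_j,\pi_j',\pi_j''\in\cP_j$ independently and uniformly. Put
\begin{equation}\label{uvn}
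u=\alpha\prod_{j\notin I_1}\pi_j,\qquad v=\beta\prod_{j\notin I_1}\pi_j',\qquad n=\prod_{j\in I_2}N\pi_j''.
\end{equation}
With $U=X_0\prod_{j\notin I_1}Y_j$ and $H=\prod_{j\in I_2}Y_j$, define
\[
\Theta(c;I_1,I_2)=UC\cdot\PP([u,cv]=n).
\]

The vectors $u$ and $v$ are primitive. Each takes any given value with probability at most $e^{O(J^2)}/U$. The law $\nu$ of $n$ is bounded by $e^{O(J^2)}/H$, and $n/\bn(H)=1+O(Je^{-J})$.

The values of $u$ lie in a set $\mathcal W$ of volume $O(U)$ as in Lemma \ref{frames}, and so do those of $v$. At $w$ this uses $\bb_w\in F_w^\times+\omega$. At $v_0$ it is clear if $k$ is a field. If $k$ is split, the first component of $u=a+b\omega$ at $v_0$ dominates the second. Then $a$ is comparable to the first component, because $\omega$ is invertible, and $b/a$ varies by at most a constant times the ratio of the components. The same applies to $v$.

\begin{proposition}\label{avg}
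There are numbers $\mathfrak S(c)\asymp1$, independent of the partition, such that
\[
\Theta(c;I_1,I_2)=\mathfrak S(c)+O(e^{-J/2})
\]
for all $c\in\cC$ whenever $I_2\neq\emptyset$.
\end{proposition}

For the rest of this section we fix $c$ and a partition with $I_2\neq\emptyset$.

\subsection{Equidistribution in a thin strip}
Put $\zeta=\bar uv/\gamma$ and $z=\gamma c\zeta$, so that $[u,cv]=[1,z]$. Write $z=\bn(UC)\bb\exp\lambda$ with $\lambda$ small. Let $z^*$ and $\lambda^*$ be obtained by replacing every random prime with its continuous model. Put $\varsigma=H/(UC)$.

\begin{lemma}\label{strip}
Let $\|\fq\|\leq\exp(O(J^5))$, and let $G$ be the group of invertible classes of $\OO$ modulo $\fq\fM$ that are congruent to $1$ modulo $\fM$. Let $\cI\subset F_\infty$ be a cube of side $1/Q$ near $1$. For $\zeta_0\in G$,
\[
\PP\big([1,z]\in\bn(H)\cI,\ \zeta\equiv\zeta_0\big)=|G|^{-1}\PP\big([1,z^*]\in\bn(H)\cI\big)+O(\varsigma/T).
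\]
\end{lemma}

\begin{proof}
Write $\lambda=(\vartheta,\varphi)\in\R^{d_0}\times\R^{2d-d_0}$. The condition on $[1,z]$ forces $|\vartheta|\ll\varsigma^{1/d_0}$. After rescaling $\vartheta$ by this amount, it says that a submersion with bounded derivatives takes a value in a box. Hence it has smooth upper and lower approximations that differ by $O(\varsigma/T)$ in $L^1$. Their Fourier coefficients at $(m,l)\in\Z^{d_0}\times\Z^{2d-d_0}$ are
\begin{equation}\label{decay}
\ll_A\varsigma\,(1+|m|\varsigma^{1/d_0}/T)^{-A}(1+|l|/T)^{-A}.
\end{equation}
The variable $\lambda^*$ has bounded density, so the difference between the approximations is acceptable.

For a character $\chi$ of $G$, put
\[
S(m)=\E\,\chi(\zeta)e^{i(m\cdot\vartheta+l\cdot\varphi)},\qquad S^*(m)=\mathbf 1_{\chi=1}\E\,e^{i(m\cdot\vartheta^*+l\cdot\varphi^*)}.
\]
Up to a phase, $S$ is a product of averages over the individual primes. Let $S_0,S_1,S_2,S_1'$ be the factors belonging to $\Pi_0,\Pi_1,\Pi_2,\Pi_1'$.

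Let $\mathcal M$ be any cube of side $T^2\varsigma^{-1/d_0}$. It has at most $U/Y_0$ points, because $H\geq Y_0^2$. Apply Cauchy--Schwarz, and then Lemma \ref{mean}(a) to $u/\cN\Pi_0$ and to $v$. This is legitimate because two proportional primitive vectors differ by a unit, and in our small regions that unit must be $1$. We obtain
\begin{equation}\label{L1}
\sum_{m\in\mathcal M,\ |S_0(m)|\leq h}|S(m)|\leq hT\qquad(0<h\leq1).
\end{equation}
Parseval's identity gives $\sum_m|S^*(m)|\ll1$. In view of \eqref{decay} and \eqref{L1} with $h=1$, it now suffices to prove that
\begin{equation}\label{central}
\sum_{m\in\mathcal M}|S(m)-S^*(m)|\ll_AT^{1-A}
\end{equation}
for every large $A$, when $|l|\leq T^2$ and $\mathcal M$ is centred at $0$.

The range $|m|\leq T^A$ is covered by Lemma \ref{PNT}. Here we use that the residue pairs $(\Xi,\Xi')$ congruent to $1$ modulo $M$ map onto $G$, because $M$ is admissible. For $|m|>T^A$, the continuous model of each of the six main primes contributes a factor $O(1/|m|)$, so $S^*$ is negligible. The terms with $|S_0(m)|\leq T^{-A}$ are covered by \eqref{L1}.

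To count the remaining $m$, take $r=\lceil\log U/\log Y_0\rceil$ and apply Lemma \ref{mean}(a) to $S_0^r$. Distinct products of $r$ elements $\cN\Pi_0$ are non-proportional, since these elements lie over distinct split primes of $F$. The number of remaining $m$ is therefore at most
\[
T^{2Ar}\,r!\,O(\log Y_0)^r=\exp(O(rJ^6))=Z^{o(1)}.
\]
On this set, Lemma \ref{mean}(b) gives $\sum|S_1S_2|\ll\log Z$, while Lemma \ref{PNT} gives $S_1'(m)\ll T^{-A}$. This proves \eqref{central}.
\end{proof}

\subsection{The average over sifted integers}
Let $\mathfrak m_1=[1,\omega\fM]$, taken locally at the primes dividing $M$ and extended trivially elsewhere. Since $n=[1,\omega n]$ and $n\in1+\fM$, the measure $\nu$ is supported on $1+\mathfrak m_1$. Fix a power $M'\in\mathfrak m_1$ of $M$ so large that every local unit of $F$ congruent to $1$ modulo $M'$ is the norm of a local unit of $L$ congruent to $1$ modulo $M$.

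Partition $F_\infty$ into cubes $\cI$ of side $1/Q$. A \emph{cell} is the set of $n\in\bn(H)\cI$ in one residue class modulo $M'$. We consider only the $O(Q^d)$ cells that meet the support of $\nu$. Put $Q_1=Q^{20d}$, and call $n$ \emph{rough} if it has no prime factor of norm at most $Q_1$. Let $\nu^\sharp$ give each cell the same mass as $\nu$, spread uniformly over the rough elements of the cell.

Suppose that $\zeta$ is uniform in the group $G$. At the primes dividing $M$, the element $[1,z]$ is then uniform on $1+\mathfrak m_1$. At $\fp\nmid M$, it vanishes with probability
\[
g(\fp)=\begin{cases}(\|\fp\|-\chi_k(\fp))^{-1}&\text{if }\fp\nmid N(\gamma c),\\0&\text{if }\fp\mid N(\gamma c).\end{cases}
\]
Here $\chi_k(\fp)=\pm1$ according as $\fp$ is split or inert, and the second case uses that $\gamma c$ is primitive.

Apply the fundamental lemma of the sieve \cite[Chapter 6]{FI}, at level $Q_1^J$, to two sequences on a cell. The first is $\PP([1,z]=n)$, whose remainders are bounded by Lemma \ref{strip}. The second is the constant $1$, whose remainders are bounded by \eqref{lattice}. The numbers of moduli and of residue classes involved are $T^{o(1)}$. So the mean of $\PP([1,z]=n)$ over the rough elements of the cell is
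\[
(1+O(e^{-J}))\,\|\mathfrak m_1\|\,\frac{\PP([1,z^*]\in\bn(H)\cI)}{H\vol(\cI)}\prod_{\substack{\|\fp\|\leq Q_1\\ \fp\nmid M}}\frac{1-g(\fp)}{1-\|\fp\|^{-1}}.
\]
The product is $\asymp1$, since $\sum_{\fp\mid Nc}\|\fp\|^{-1}\ll J^3/Y_*$.

The labels change $\lambda^*$ by only $O(Je^{-J})$. Without them, $\lambda^*$ has a uniformly Lipschitz density that does not depend on the partition. This density is $\gg1$ near $0$, because the cubes for $\Pi_1'$ and $\Pi_2'$ have radius $10\eta$. Finally, $n/\bn(UC)=[1,\bb]+O(Je^{-J})$ on every cell. We conclude that
\begin{equation}\label{sifted}
UC\cdot\E\,\nu^\sharp([u,cv])=\mathfrak S(c)+O(e^{-J/2}),
\end{equation}
where $\mathfrak S(c)\asymp1$ does not depend on the partition.

\subsection{Returning to products of labels}
Put $\Psi=\nu-\nu^\sharp$. Then $|\Psi|\leq Q^{o(1)}/H$ and $\sum|\Psi|\leq2$. By \eqref{sifted}, Proposition \ref{avg} will follow from
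\begin{equation}\label{minor}
\E\,\Psi([u,cv])\ll Q^{-1/5}/U.
\end{equation}

For a cell $\mathcal J$, write $\Psi_{\mathcal J}(\chi)=\sum_{n\in\mathcal J}\Psi(n)\chi(n)$. Call a primitive character with conductor of norm $O(H)$ \emph{bad} if $|\Psi_{\mathcal J}(\chi)|>Q^{-3d}$ for some $\mathcal J$. Apply \eqref{huxley} to $\Psi_{\mathcal J}(\chi)^2$ and use the second moment of the divisor function. This shows that there are at most $Q^{13d+o(1)}$ bad characters.

No character with conductor of norm at most $Q_1$ is bad. Indeed, if it is trivial on the classes congruent to $1$ modulo $M'$, then $\Psi_{\mathcal J}(\chi)=0$. Otherwise we treat $\nu$ and $\nu^\sharp$ separately. For $\nu$, fix all labels but one, approximate the condition $n\in\mathcal J$ by a Fourier series, and use Lemma \ref{PNT}. The resulting characters of $L$ have $\delta_\chi=0$, by the choice of $M'$. For $\nu^\sharp$, use \eqref{lattice} and the fundamental lemma at level $Q_1^{J^7}=H^{o(1)}$ in each residue class. Both sums are $O(1/T)$.

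Let $\phi$ be a smooth majorant of the range of $cv$, obtained from a fixed compactly supported function on $k_\infty^\times$ by a multiplicative translation. By Cauchy--Schwarz,
\begin{equation}\label{CS}
|\E\,\Psi([u,cv])|^2\leq\frac{Q^{o(1)}}{U^3}\sum_{u_1,u_2}|\Phi(u_1,u_2)|,
\end{equation}
where $u_1,u_2$ run over the values of $u$ and
\[
\Phi(u_1,u_2)=\sum_{y\in\Lambda}\phi(y)\Psi([u_1,y])\Psi([u_2,y]).
\]
Each value of $[u_1,y]$ arises $O(C)$ times, so $|\Phi|\leq Q^{o(1)}/H$.

Complete $u_1$ to a frame and write $u_2=su_1+mu_1^*$, where $(s,m)=\oo$. With $n_i=[u_i,y]$, we have
\begin{equation}\label{y}
my=n_1u_2-n_2u_1.
\end{equation}
Thus $\Phi=0$ unless $m/\bn(H)$ is bounded. Since $s+m\tau$ is bounded, each $m$ arises from $O(U)$ pairs $(u_1,u_2)$.

Discard those $m$ that are divisible by the conductor of a bad character. Discard also those for which $m/\bn(H)$ has absolute value below $Q^{-1/2}$ at some archimedean place. There are $O(HQ^{-1/2})$ discarded values, and they contribute at most $UQ^{-1/2+o(1)}$ to the sum in \eqref{CS}.

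For any other $m$, a given class $s$ modulo $m$ confines $\tau$ to a box of volume $O(1/\|m\|)$. By Lemma \ref{frames}, this class arises from $O(U/\|m\|)$ pairs. Moreover, \eqref{y} identifies the vectors $y\in\Lambda$ with the pairs satisfying $n_2\equiv sn_1\pmod m$.

The $n_i$ are rough, so those that are not coprime to $m$ have total weight at most $Q^{o(1)}/Q_1$ and may be omitted. When $n_1,n_2$ range over cells $\mathcal J_1,\mathcal J_2$, the weight $\phi(y)$ varies by $O(Q^{-1/2})$. Replacing it by a constant on each pair of cells therefore costs $O(Q^{-1/2})$ in total, after summation over $s$. By Cauchy--Schwarz and orthogonality,
\[
\sum_{s}\bigg|\sum_{\substack{n_i\in\mathcal J_i,\ (n_i,m)=\oo\\ n_2\equiv sn_1\ (\mathrm{mod}\ m)}}\Psi(n_1)\Psi(n_2)\bigg|\leq\bigg(\sum_{\chi\bmod m}|\Psi_{\mathcal J_1}(\chi)\Psi_{\mathcal J_2}(\chi)|^2\bigg)^{1/2}\leq Q^{-3d+o(1)}.
\]
In the last step we used that no character modulo $m$ is induced by a bad one, and that $\sum_\chi|\Psi_{\mathcal J_2}(\chi)|^2\leq Q^{o(1)}$ by \eqref{lattice}.

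There are $O(Q^{2d})$ pairs of cells, and $\sum_m\|m\|^{-1}=Q^{o(1)}$. Hence the sum in \eqref{CS} is at most $UQ^{-1/2+o(1)}$. This proves \eqref{minor} and Proposition \ref{avg}. \qed

\section{Proof of Proposition \ref{key} -- Part II: Removing the average and conclusion}\label{part2}

\subsection{Discarding heavy solutions}
Let $\cT$ be the set of $t\in\oo$ for which $t/\bn(C)$ lies in a sufficiently large fixed cube about $0$. Put
\[
V_\cC=\sum_{c\in\cC}\|Nc\|^{-1},\qquad \Delta=2V_\cC|\cT|\asymp|\cC|/C.
\]
For large $J$ we have $\Delta\geq\exp(J^3)$. Call a triple $(u,v,c)$ \emph{heavy} if either of the numbers
\[
\#\{(t,c')\in\cT\times\cC:c'\mid cv+tu\},\qquad \#\{(t,c')\in\cT\times\cC:\bar c'\mid\bar cu+tv\}
\]
exceeds $\Delta$, and \emph{light} otherwise. Given $c$, this property depends only on $u$ and $v$ modulo the norms of the small primes. It is unchanged when $u$ and $v$ are multiplied by a common label. Let $\Theta^\flat$ be defined like $\Theta$, but with only light triples counted.

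\begin{lemma}\label{heavy}
For every partition, the mean of $\Theta-\Theta^\flat$ over $c\in\cC$ is $O(e^{-J})$.
\end{lemma}

\begin{proof}
The two conditions are symmetric, so we treat the first. Suppose for the moment that each small prime $\varpi$ is assigned an independent uniform class $t_\varpi$ modulo $N\varpi$. Put
\[
\Gamma=\sum_{t\in\cT}\prod_i\sum_{\varpi\in\mathcal R_i}\mathbf 1_{t\equiv t_\varpi},\qquad r_i=\sum_{\varpi\in\mathcal R_i}\|N\varpi\|^{-1}\asymp Y_*^{-1/(6d)}.
\]
Then $\E\Gamma=\Delta/2$. Write each indicator as its mean plus a centred term, and expand. Terms that involve different sets of centred primes are orthogonal. By \eqref{lattice}, the number of $t\in\cT$ in a random class modulo $\mathfrak c$ has variance $O(|\cT|^{2-1/d}/\|\mathfrak c\|)$. Chebyshev's inequality therefore gives
\[
\PP(\Gamma>\Delta)\ll|\cT|^{-1/d}\prod_i(1+r_i^{-1})\leq V_\cC\exp(-J^3).
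\]

Now fix $n$. Complete $u$ to a frame with $\tau$ bounded, and write $cv=tu+nu^*$. The vector $cv$ determines $c$ and $v$. Split the range of $\tau$ into cubes of side $1/H$. On each cube, $t$ is confined to a set of $O(C)$ elements.

For fixed $t$, the first count in the definition of heaviness is $\Gamma$, with $t_\varpi\equiv-t-nu^*/u\pmod\varpi$. Among frames modulo $\prod N\varpi$ in which $u$ is invertible, these classes are independent and uniform. By Lemma \ref{frames}, there are $O(U\Delta\exp(-J^3))$ heavy triples with $[u,cv]=n$. Each pair $(u,v)$ has probability at most $e^{O(J^2)}/U^2$, and the lemma follows.
\end{proof}

\subsection{The graph}
Put $X=X_0\prod_jY_j$ and
\[
\mathbf u=\cN\Big\langle Y_0Z\prod_jY_j\Big\rangle\,\overline{\cN\langle JZ\rangle}.
\]
Fix a compact symmetric neighbourhood $\mathcal K$ of $1$ in $k_\infty^\times$ such that, for $I_1=\emptyset$, the vectors $u,v$ of \eqref{uvn} lie in $\mathbf u\mathcal K$. Let $\mathcal V_i$ be the set of primitive $u\in\mathbf u\mathcal K^i$ that are coprime to the norms of all small primes. Let $\mathcal D$ be the set of products of small primes with all exponents in $[0,J^3]$. For every $c\in\cC$, the proportion of $D\in\mathcal D$ with $Dc\in\mathcal D$ is $\kappa=(1+J^{-3})^{-2J^3}\asymp1$.

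A \emph{position} is a triple $(\pm,u,D)$ with $u\in\mathcal V_4$ and $D\in\mathcal D$. For a label $\pi$, put $p_\pi=\|N\pi\|$, and define the $\pi$-lines by the class of $Du$ in the projective line $\mathbb P(\Lambda/N\pi\,\Lambda)$. For a type $\mathbf e$, put $n(\mathbf e)=\prod_{e_j\ne*}Ne_j$. We join $(+,u,D)$ and $(-,v,Dc)$ by an edge of type $\mathbf e$ and weight $W=1/\Delta$ whenever
\[
c\in\cC,\qquad [u,cv]=n(\mathbf e),\qquad (u,v,c)\text{ is light}.
\]

Property (W1) is clear. The neighbours of $(+,u,D)$ of a given type are determined by the vectors $cv$. Any two of these vectors differ by $tu$ with $t\in\cT$, provided that the cube defining $\cT$ is large in terms of $\mathcal K$. So the existence of one light triple bounds their number by $\Delta$, which gives (W2).

If $\pi$ is not an entry of $\mathbf e$, then $u$ and $cv$ are independent modulo $N\pi$. As $\|t\|\ll C=o(p_\pi)$, different neighbours lie on different $\pi$-lines. This gives (W3) with $\delta=\exp(-J^3)$. At a position $(-,v,D')$ we argue in the same way with the vectors $\bar cu$.

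Finally, $V_j=e^{-O(J)}$ and $\mu(\pi)\leq\delta$. So the numerical hypotheses of Proposition \ref{trace} hold for every even $R=J^{O(1)}$ with $R\geq4$.

Retain the labels at random, as in Section \ref{random}. An \emph{arithmetic state} is a position with $u\in\mathcal V_1$, together with retained labels $\pi_j\in\cP_j$ that divide $u$. From now on, $B$ is the matrix \eqref{B} on arithmetic states.

Define a vector $\mathbf f$ on the $+$ states by letting its value be the multiplicity of $u/\prod_j\pi_j$ as a value of $\alpha$. Define $\mathbf g$ on the $-$ states in the same way, using $\beta$. Extend both by zero, and write $|\cdot|_2$ for the Euclidean norm. With $\Upsilon=|\mathcal D|\prod_j(\rho|\cP_j|)$, we have
\begin{equation}\label{norms}
\E|\mathbf f|_2^2\asymp\Upsilon N_\alpha,\qquad \E|\mathbf g|_2^2\asymp\Upsilon N_\beta.
\end{equation}

\subsection{Comparison with the random model}
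\begin{lemma}\label{transfer}
We have $\E|B\mathbf f|_2^2\ll0.99^{2J}\,\E|\mathbf f|_2^2$.
\end{lemma}

\begin{proof}
Put $H_0=\exp(J^{A_2})$ and $R=2J^{A_2}$. Let $(+,u_0,D_0)$ be a position that can occur in the support of $\mathbf f$. Complete $u_0$ to a frame with $\tau$ bounded, so that $u_0^*/u_0$ is bounded too. Give each position $(\pm,u,D)$ the coordinates $x,x'\in\oo$ defined by
\[
\bar D_0Du=xu_0+x'u_0^*.
\]

We first show that short walks stay in a small set. For any invertible $y,y'$ we have
\[
\frac{y'/\bar y'}{y/\bar y}=1+(\omega-\bar\omega)\frac{[y,y']}{y\bar y'}.
\]
So along an edge, $Du/\overline{Du}$ changes at $v_0$ by a factor $1+O(\exp(J^{15})X^{-1/d_0})$. The elements of $\mathcal D$ and their inverses have size $\exp(J^{O(1)})$ at all archimedean places. Since $x'=[D_0u_0,Du]$, every position within $R$ steps of $(+,u_0,D_0)$ has coordinates of size at most $H_0$ at all archimedean places, provided that $A_2$ is large. There are $H_0^{O(1)}$ states over such positions.

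Next we classify the starting points. Let $\fq_0=\prod_\varpi(N\varpi)^{2J^3+1}$, where the product is over the small primes. Classify $(u_0,D_0)$ by $D_0$, by the frame modulo $\fq_0$, and by a cube of side $H_0^{-3}$ that contains $u_0^*/u_0$. There are $H_0^{O(1)}$ classes. In each class choose a representative frame $(\tilde u_0,\tilde u_0^*)$, and let $\Omega$ be the set of positions whose coordinates in this frame have size at most $H_0$.

For another member $u_0$ of the class, consider the map
\[
u\longmapsto\tilde u=(x\tilde u_0+x'\tilde u_0^*)/(\bar D_0D)
\]
on positions with $u\in\mathcal V_1$ and coordinates of size at most $H_0$. By the choice of $\fq_0$, the vector $\tilde u$ lies in $\Lambda$, is primitive, and is congruent to $u$ modulo $\prod N\varpi$. Also $\tilde u/\tilde u_0=u/u_0+o(1)$, so $\tilde u\in\mathcal V_4$. The map preserves the determinant equations and lightness. It therefore identifies these positions with an induced subgraph of $\Omega$.

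The condition $\pi\mid u$ says that $(x:x')$ is a particular point $\ell_\pi\in\mathbb P^1(\oo/N\pi)$, which depends only on the frame modulo $N\pi$. Let $B_\Omega(\ell)$ be the matrix of Section \ref{random} on $\Omega$ with these lines. Closed walks of length $R$ do not leave the positions just considered. By interlacing, the sum of the diagonal entries of $B^R$ over the states at $(+,u_0,D_0)$ is at most $\tr B_\Omega(\ell)^R$.

This trace is non-negative. So we may extend the sum over the class to all frames with $u_0\in\mathcal W$ and $\tau$ in a fixed box, where $\vol(\mathcal W)\ll X$. The trace is a linear combination of indicator functions, each prescribing at most $JR$ lines. The moduli and the total mass of the coefficients are $\exp(J^{O(1)})=X^{o(1)}$. For a uniform frame modulo a product of distinct $N\pi$, the points $\ell_\pi$ are independent and uniform.

Lemma \ref{frames} therefore replaces the sum over frames by $O(X)$ times the expectation in Section \ref{random}, with error $O(X^{1-c_0})$. Summing over the classes and applying Proposition \ref{trace}, we get
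\[
\E\sum_{\mathbf f(\mathbf s)\neq0}B^R(\mathbf s,\mathbf s)\leq XH_0^{O(1)}0.98^{JR}.
\]
The matrix $B^R$ is positive semidefinite, its relevant rows have $H_0^{O(1)}$ non-zero entries, and $\mathbf f$ is bounded. Hence $\E\langle B^R\mathbf f,\mathbf f\rangle$ satisfies a bound of the same form.

With $h=0.99^J$, the spectral theorem gives
\[
|B\mathbf f|_2^2\leq h^2|\mathbf f|_2^2+h^{2-R}\langle B^R\mathbf f,\mathbf f\rangle.
\]
Since $\E|\mathbf f|_2^2\geq X/H_0$ and $(0.98/0.99)^{JR}\leq H_0^{-J/50}$, the expectation of the last term is negligible.
\end{proof}

\subsection{Conclusion}
By Lemma \ref{transfer}, \eqref{norms} and Cauchy--Schwarz,
\begin{equation}\label{small}
\E\langle B\mathbf f,\mathbf g\rangle\ll0.99^J\,\Upsilon\sqrt{N_\alpha N_\beta}.
\end{equation}

We now compute the left-hand side. Let $I_0$, $I_1$ and $I_2$ be the sets of refresh, keep and swap slots of an edge. If $\pi_j=\pi_j'$, then $N\pi_j$ divides $n(\mathbf e)$, which forces $e_j=\pi_j$. In particular, the two labels in a refresh slot are distinct. We may allow $\pi_j=\pi_j'$ in a swap slot if we compensate by changing the weight of the corresponding keep by a factor $1+O(e^{-J})$.

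Each distinct label is retained with probability $\rho(1+O(e^{-J}))$. Up to factors $1+O(e^{-J})$, we have $V_j=\rho|\cP_j|/Y_j$ and $\mu(\pi)=1/|\cP_j|$. So, when the sums over labels are written as averages, a refresh, a keep and a swap have weights $\rho|\cP_j|$ times
\[
(1-\epsilon)Y_j,\qquad \epsilon,\qquad -\epsilon Y_j,
\]
respectively, again up to factors $1+O(e^{-J})$. Dividing out the kept labels leaves the variables \eqref{uvn}. Thus
\[
\E\langle B\mathbf f,\mathbf g\rangle=\frac{\kappa\Upsilon N_\alpha N_\beta|\cC|}{\Delta X_0C}\sum_{I_0,I_1,I_2}(1-\epsilon)^{|I_0|}\epsilon^{|I_1|}(-\epsilon)^{|I_2|}\big(1+O(Je^{-J})\big)\,\E_c\Theta^\flat(c;I_1,I_2),
\]
where $\E_c$ is the mean over $\cC$. As $\Delta\asymp|\cC|/C$, the bound \eqref{small} shows that the last sum is $O(0.99^J(\log Z)^3)=o(1)$.

The signed weights of all partitions add up to $(1-\epsilon)^J$, and those with $I_2=\emptyset$ add up to $1$. The absolute values of the weights add up to $1.05^J$. By Proposition \ref{avg} and Lemma \ref{heavy}, the terms with $I_2\neq\emptyset$ therefore contribute $-\E_c\mathfrak S(c)+o(1)$. Since $\mathfrak S(c)\asymp1$, some term with $I_2=\emptyset$ must be positive.

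We have found a solution of $[u,cv]=1$. Thus $\bar ucv=t+\omega$ for some $t\in\oo$. By construction, $\bar ucv=\gamma\,\cN\Xi\,\overline{\cN\Xi'}$, where $\Xi$ and $\Xi'$ are products of the required prime elements. Above every $w$, the quotients $\Xi/\by$ and $\Xi'/\by'$ lie in $\exp\cB(15\eta)$, and $\eta$ was arbitrarily small. Finally, $\|N(t+\omega)\|\gg X_0^2$ tends to infinity with $J$, so we obtain infinitely many $t$. This proves Proposition \ref{key}, and with it Theorems \ref{T1} and \ref{T2}. \qed

\begin{thebibliography}{99}
\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, {\it Quadratic polynomials represented by norm forms.} Geom. Funct. Anal. 22 (2012), 1124--1190.
\bibitem{CWX} Y. Cao, D. Wei and F. Xu, {\it Strong approximation for a family of norm varieties.} arXiv:1803.11003.
\bibitem{Col} M. D. Coleman, {\it A zero-free region for the Hecke $L$-functions.} Mathematika 37 (1990), 287--304.
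\bibitem{CTH} J.-L. Colliot-Th\'el\`ene and D. Harari, {\it Approximation forte en famille.} J. Reine Angew. Math. 710 (2016), 173--198.
\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, {\it Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms.} Compos. Math. 145 (2009), 309--363.
\bibitem{DSW} U. Derenthal, A. Smeets and D. Wei, {\it Universal torsors and values of quadratic polynomials represented by norms.} Math. Ann. 361 (2015), 1021--1042; arXiv:1202.3567.
\bibitem{DW} U. Derenthal and D. Wei, {\it Strong approximation and descent.} J. Reine Angew. Math. 731 (2017), 235--258; arXiv:1311.3914.
\bibitem{FI} J. B. Friedlander and H. Iwaniec, {\it Opera de cribro.} American Mathematical Society, Providence, RI, 2010.
\bibitem{HBS} D. R. Heath-Brown and A. N. Skorobogatov, {\it Rational solutions of certain equations involving norms.} Acta Math. 189 (2002), 161--177.
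\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, {\it Expansion, divisibility and parity.} arXiv:2103.06853.
\bibitem{Hux} M. N. Huxley, {\it The large sieve inequality for algebraic number fields.} Mathematika 15 (1968), 178--187.
\bibitem{JT} O. J\"arviniemi and J. Ter\"av\"ainen, {\it Gaussian almost primes in almost all narrow sectors.} Rev. Mat. Iberoam. 40 (2024).
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, {\it Multiplicative functions in short intervals.} Ann. of Math. (2) 183 (2016), 1015--1056.
\bibitem{Mit} V. Mitankin, {\it Integral points on generalised affine Ch\^atelet surfaces.} arXiv:1802.10012.
\bibitem{OA1} OpenAI, {\it Weighted dilation graphs, smooth shifted primes and totient fibers.} Preprint, 2026, \url{https://github.com/openai/math}.
\bibitem{OA2} OpenAI, {\it The Poisson--Dirichlet law for prime predecessors.} Preprint, 2026, \url{https://github.com/openai/math}.
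\bibitem{Pil} C. Pilatte, {\it Improved bounds for the two-point logarithmic Chowla conjecture.} arXiv:2310.19357.
\bibitem{Sko} A. N. Skorobogatov, {\it Beyond the Manin obstruction.} Invent. Math. 135 (1999), 399--424.
\bibitem{Tao} T. Tao, {\it The logarithmically averaged Chowla and Elliott conjectures for two-point correlations.} Forum Math. Pi 4 (2016), e8.
\bibitem{Wal} M. N. Walsh, {\it Shifted convolutions of divisor functions.} arXiv:2610.40439.
\end{thebibliography}
\end{document}
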